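\documentclass[aps,amssymb]{revtex4}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\begin{document}
\title{A Coulomb gas series for the crossing probability of near-critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cardy's formula gives the scaling limit of the probability that critical percolation crosses a conformal rectangle. This probability is known to have a scaling limit throughout the near-critical window, but no formula for that limit has been available. In this article, we find one for site percolation on the triangular lattice.

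First, we prove that for every $n$, the normalized Fourier--Walsh coefficient of the critical crossing event at $n$ distinct points converges to an explicit $(n-1)$-fold Coulomb gas integral. These limits obey the null-state equations that conformal field theory predicts for the energy operator. Next, we prove that their integrals are the terms of an everywhere-convergent series for the near-critical crossing probability. In particular, the crossing probability of a rectangle is an entire function of the near-critical parameter, and all of its Taylor coefficients are explicit. The proof adapts the method by which Flores and Kleban identify solutions of null-state equations, that of collapsing intervals.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This article extends Cardy's crossing formula away from the critical point. In this introduction, we set up the problem, review earlier work and the method that we borrow, and state our results.

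We color the faces of a hexagonal lattice, each of area $\delta^2$, open or closed independently. Unless we say otherwise, each color has probability $1/2$. A \emph{quad} is a simply connected domain $\Omega\neq\mathbb{C}$ with four distinct prime ends $\bx=(x_1,x_2,x_3,x_4)$ in counterclockwise order. We approximate it by quads $\Omega^\delta$ built from hexagons, in the Carath\'eodory sense. That is, uniformizing maps from the disc converge locally uniformly, and the preimages of the marked points converge. We let $f$ be the indicator of an open path in $\Omega^\delta$ from the arc $(x_1,x_2)$ to the arc $(x_3,x_4)$. Cardy \cite{cardy} predicted, and Smirnov \cite{smirnov} proved, that $\E f$ tends to a conformal invariant. In the upper half-plane $\HH$, with $x_1<x_2<x_3<x_4$, it equals
\be\label{cardy}
A_0(\bx)=c_0\prod_{i<k\leq3}(x_k-x_i)^{1/3}\int_{x_3}^{x_4}\prod_{i\leq3}(u-x_i)^{-2/3}\,\dd u,\qquad c_0:=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}.
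\ee

Now we let $\alpha=\alpha(\delta)=\delta^{5/4+o(1)}$ be the probability that four arms of alternating colors join the neighbors of a hexagon to distance one. In the \emph{near-critical} model $\E_\lambda$, the hexagon $s$ is open with probability
\be\label{window}
p(s)=\tfrac12\big(1+\lambda(s)\,\delta^2/\alpha\big)
\ee
for a given continuous function $\lambda$. We set $\chi_s=1$ (resp.\ $-1$) if $s$ is open (resp.\ closed), and $\chi_S=\prod_{s\in S}\chi_s$. Then
\be\label{walsh}
\E_\lambda f=\sum_S\hat f(S)\prod_{s\in S}\frac{\lambda(s)\,\delta^2}{\alpha},\qquad\hat f(S):=\E[f\chi_S].
\ee
The numbers $\hat f(S)$ are the \emph{Fourier--Walsh coefficients} of the critical crossing event. In the language of conformal field theory (CFT), they are correlation functions of energy operators. We have three goals:
\begin{enumerate}
\item\label{goal1} Find the scaling limit of $\hat f(S)$ for sets $S$ of every fixed size.
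\item\label{goal2} Prove that this limit obeys the null-state partial differential equations (PDEs) of the energy operator.
\item\label{goal3} Pass to the limit in (\ref{walsh}), and so obtain a formula for the near-critical crossing probability.
\end{enumerate}

The window (\ref{window}) originates in the work of Kesten \cite{kesten}. Garban, Pete, and Schramm \cite{gps13,gps18} proved that the model has a scaling limit there, and Yao \cite{yao} recently treated its loop ensemble. The interfaces of this limit are singular with respect to SLE$_6$ \cite{nw}. The massive observables of Makarov and Smirnov \cite{ms} do not cover this model, and the authors of \cite{gps13} remark in their introduction that they see no way from their proposed massive SLE$_6$ to exact results such as (\ref{cardy}). Quantitative knowledge of the limiting crossing probability mostly concerns large $|\lambda|$, where Pete proved tail bounds \cite{asp} and Delfino and Viti made field-theoretic predictions \cite{dv}. On the Fourier side, sharp estimates of the spectrum are known \cite{bks,gps10}, but exact values are known only for $|S|=1$. In that case, $2\hat f(S)$ is the probability that a hexagon is pivotal. Its limit is conformally covariant \cite{gps13,cf1}, it was predicted by Flores, Kleban, and Ziff \cite{fkz}, and it corresponds to Zhan's two-curve Green's function \cite{zhan}. Camia and Feng \cite{cf2} study a related lattice energy field. We know of no earlier formula for $|S|\geq2$.

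Our method comes from Flores and Kleban \cite{fk123,fk4}. They study solutions of the null-state PDEs of multiple SLE$_\kappa$ through limits that collapse an interval and leave a solution with two fewer points. They prove that these limits determine the solution, and they evaluate the same limits on Coulomb gas integrals \cite{df}. In the appendix of \cite{fk4}, they find that if $8/\kappa$ is odd, then the integration contours fall apart into simple loops, and a collapse produces a Cauchy residue times the power $2/\kappa$ of the interval's length. We apply this scheme to the vertical intervals $[\bar z_j,z_j]$ that join the points of $S$ to their mirror images. The relevant speed for these intervals is $\kappa=8/3$, the dual of the percolation value $\kappa=6$.

To state the result, we take $\bz=(z_1,\ldots,z_n)\in\HH^n$ with $\re z_1<\ldots<\re z_n$. We let
\be
R(u):=\prod_{j=1}^n\sqrt{(u-z_j)(u-\bar z_j)},
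\ee
with cuts along the intervals $[\bar z_j,z_j]$ and $R(u)\sim u^n$ at infinity. We let $\Gamma_j$ be a counterclockwise simple loop around the $j$th cut alone. For any $m\in\{1,\ldots,n\}$, we define
\begin{align}
Z_n(\bx;\bz)&:=\prod_{i<k}(x_k-x_i)^{1/3}\prod_{i,j}|x_i-z_j|^{-1}\prod_j(\im z_j)^{3/4}\prod_{j<k}|z_j-z_k|^{3/2}|z_j-\bar z_k|^{3/2},\label{Z}\\
J_n(\bx;\bz)&:=(-1)^{m-1}\Bigg(\prod_{j\neq m}\oint_{\Gamma_j}\frac{\dd u_j}{6\pi\ii}\Bigg)\prod_{j\neq m}\frac{\prod_{i=1}^4(u_j-x_i)}{R(u_j)^3}\prod_{\substack{j<k\\ j,k\neq m}}(u_j-u_k)^3.\label{J}
\end{align}
Lemma \ref{gaslem} shows that $J_n$ does not depend on $m$. For example, $J_1=1$, and $J_2$ is a complete elliptic integral.

\begin{theorem}\label{fourierthm}
There is a constant $b>0$ such that the following is true for all $n\geq1$. Suppose that $\Omega^\delta\to\Omega$ and that the hexagons of $S=\{s_1,\ldots,s_n\}$ tend to distinct points $z_1,\ldots,z_n\in\Omega$. Then
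\be\label{cov}
\lim_{\delta\to0}\alpha^{-n}\hat f(S)=A_n^\Omega(\bx;\bz)=\prod_{j=1}^n|\varphi'(z_j)|^{5/4}\,A_n\big(\varphi(\bx);\varphi(\bz)\big)
\ee
for any conformal map $\varphi:\Omega\to\HH$ with $\varphi(x_1)<\ldots<\varphi(x_4)$. Here, $A_n$ is continuous and symmetric in the $z_j$, and
\be\label{main}
A_n(\bx;\bz)=c_0\,b^n\,Z_n(\bx;\bz)\,J_n(\bx;\bz)\qquad\text{if }\re z_1<\ldots<\re z_n.
\ee
\end{theorem}

\begin{theorem}\label{seriesthm}
Suppose that one of the following holds.
\begin{enumerate}
\item $\Omega$ is any quad, and $\lambda$ is continuous with compact support in $\Omega$.
\item $\Omega$ is a rectangle with marked corners, $\Omega^\delta$ consists of the hexagons that meet it, and $\lambda$ is continuous on $\overline\Omega$.
\end{enumerate}
Then
\be\label{series}
\lim_{\delta\to0}\E_\lambda f=A_0^\Omega(\bx)+\sum_{n=1}^\infty\frac1{n!}\int_{\Omega^n}A_n^\Omega(\bx;\bz)\prod_{j=1}^n\lambda(z_j)\,\dd^2z_j.
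\ee
The integrals converge absolutely, and the $n$th term is at most $(C\sup|\lambda|)^n\,n^{-n/3}$ in modulus. In particular, for constant $\lambda$, the limiting crossing probability of a rectangle is an entire function of $\lambda$.
\end{theorem}

We do not compute the lattice constant $b$. It only sets the unit of $\lambda$, and replacing $\alpha$ with $b\alpha$ removes it from both theorems.

In section \ref{limitsect}, we collect the known facts that we use and state that the limit (\ref{cov}) exists. In section \ref{spinorsect}, we show that $A_n/Z_n$ is a polynomial in the marked points. In section \ref{pdesect}, we derive a null-state PDE for $A_n$ and find its limit as an interval $[\bar z_j,z_j]$ collapses. In section \ref{gassect}, we prove that these limits determine $A_n$ and that the Coulomb gas integral shares them, which achieves goals \ref{goal1} and \ref{goal2}. In section \ref{seriessect}, we achieve goal \ref{goal3}.

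\section{Scaling limits of the Fourier--Walsh coefficients}\label{limitsect}

In this section, we fix notation and list our inputs from critical percolation. The constants $C,c>0$ may change from line to line but never depend on $\delta$. We write $B(z,r)$ for a disc and $\alpha_k(r,r')$ for the probability that $k$ arms of alternating colors cross an annulus with radii $r<r'$.

\begin{fact}\label{facts}
The following are true.
\begin{enumerate}
\item\label{rsw} We have $\alpha_1(r,r')\leq C(r/r')^c$. Consequently, in the limit $\delta\to0$, a monochromatic crossing of a conformal rectangle of large extremal length has uniformly small probability \cite{nolin,ks}.
\item\label{arms} We have $\alpha_4(r,r')\alpha_4(r',r'')\leq C\alpha_4(r,r'')$, $\alpha_4(r,r')\geq c(r/r')^{4/3}$, and $\alpha_6(r,r')\leq C(r/r')^2$. Two (resp.\ three) alternating arms cross a half-annulus with probability at most $Cr/r'$ (resp.\ $C(r/r')^2$). A hexagon at a fixed point of a quad is pivotal with probability at least $c\alpha$ \cite{kesten,sw,nolin}. Also, for $\delta\leq r\leq1$,
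\be\label{fourarm}
\alpha_4(\delta,r)\leq C\alpha\,r^{-4/3},\qquad\limsup_{\delta\to0}\alpha_4(\delta,r)/\alpha\leq Cr^{-5/4},
\ee
where the second bound comes from the ratio limit theorem of \cite{gps13}.
\item\label{sle} The exploration path and its driving function converge to those of SLE$_6$ \cite{smirnov,cn,ks}. The coloring converges to a conformally invariant limit $\omega$. Open connections between piecewise smooth boundary pieces of a domain converge jointly with it to the corresponding events for $\omega$ \cite{cn,ss,gps13}.
\item\label{pivmeas} For a smooth Jordan domain $U$, let $\mu_\delta^U$ give mass $\delta^2/\alpha$ to each hexagon with four alternating arms to $\partial U$. On compact subsets of $U$, these measures have bounded second moments, and they converge jointly with the coloring to a function $\mu^U$ of $\omega$. If $\varphi$ is conformal near $\overline U$, then $\mu^{\varphi(U)}$, evaluated on $\varphi(\omega)$, is the image of $|\varphi'|^{3/4}\mu^U$. (These are the annulus versions of theorems 1.1 and 1.2 of \cite{gps13}.)
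\end{enumerate}
\end{fact}

We let $\nabla_sf$ be the value of $f$ with $s$ open minus its value with $s$ closed. This is the indicator that $s$ is pivotal. With $\nabla_S:=\prod_{s\in S}\nabla_s$, we have $\hat f(S)=2^{-|S|}\E\nabla_Sf$.

One estimate recurs below. We surround the points of $S$ with disjoint closed discs of a fixed radius, call their union $K$, and write $\PP^\zeta$ and $\E^\zeta$ for the law conditioned on a coloring $\zeta$ of $K$. Suppose that $G$ is a linear combination of crossing indicators of quads containing $K$, possibly with some hexagons outside $K$ forced open or closed. If some $s\in S$ lacks four arms to the boundary of its disc, then flipping $s$ preserves $G$ and reverses $\chi_S$. Such colorings therefore cancel in $\E[G\chi_S]$, and
\be\label{freeze}
|\E[G\chi_S]|\leq C\alpha^{|S|}\max_\zeta|\E^\zeta G|.
\ee

\begin{lem}\label{existlem}
Suppose that $\Omega^\delta\to\Omega$ and that $S$ tends to distinct points $z_1,\ldots,z_n\in\Omega$, with $n\geq0$.
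\begin{enumerate}
\item\label{exist1} The quantity $\alpha^{-n}\hat f(S)$ converges. Its limit has the covariant form (\ref{cov}) for some continuous function $A_n(\bx;\bz)$, and $A_0$ is (\ref{cardy}).
\item\label{exist2} If, instead, two marked points merge in the limit and $n=1$, then $\alpha^{-1}\hat f(S)\to0$.
\end{enumerate}
\end{lem}

The proof of this lemma uses none of the later sections, and we give it in appendix \ref{app}. Our main task is to identify
\be\label{Q}
Q_n(\bx;\bz):=A_n(\bx;\bz)/Z_n(\bx;\bz).
\ee

\section{A holomorphic spinor and the marked points}\label{spinorsect}

In this section, we determine how $A_n$ depends on $\bx$. Khristoforov and Smirnov \cite{khs} prove (\ref{cardy}) by moving one marked point into the interior of the domain, where it becomes a disorder. They also note that the colors then live on a double cover. We weight their observable with $\chi_S$, so it changes sign as the disorder circles a point of $S$. The use of such spinors follows the treatment of Ising spin correlations in \cite{chi}.

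\begin{lem}\label{polylem}
For $n\geq1$, the function $Q_n$ is a polynomial in $x_1,\ldots,x_4$ of degree at most $n-1$ in each variable.
\end{lem}

\begin{proof}
We work in the unit disc, with three boundary mid-edges $a_1,a_2,a_3$ in counterclockwise order. For another mid-edge $v$, we let $W(v)$ be the collection of sets $\xi$ of half-edges that have odd degree exactly at $a_1,a_2,a_3,v$. Each $\xi$ consists of loops and two strands, all disjoint, and we let $a_{j(\xi)}$ be the point joined to $v$.

To \emph{flip} a hexagon is to add its boundary to $\xi$ modulo two. Flips act freely and transitively on $W(v)$. So under the uniform measure $\E_v$ on $W(v)$, the restrictions of $\xi$ to regions with no common hexagon are independent. Moreover, in a simply connected region that avoids the four points, $\xi$ is the set of walls of a uniform coloring.

Next, we draw a cut from each $s\in S$ to the outside of the disc, avoiding vertices and mid-edges. We let $\sigma(\xi)$ be $-1$ raised to the number of intersections of $\xi$ with the cuts. Moving a cut across $v$ reverses $\sigma$, and moving it across any other interior point has no effect. Hence
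\be\label{spinor}
F^\delta(v):=\alpha^{-n}\,\E_v\big[\tau^{j(\xi)}\sigma(\xi)\big],\qquad\tau:=e^{2\pi\ii/3},
\ee
is a two-valued function that changes sign around each point of $S$. It has four properties.

\emph{1. Discrete holomorphicity.} Let $v_1,v_2,v_3$ be the mid-edges around an interior vertex $w$, in counterclockwise order, and keep the cuts away from $w$. Adding the half-edge $[w,v_k]$ modulo two identifies $W(v_k)$ with the configurations that have odd degree at $w,a_1,a_2,a_3$. This groups the elements of the three sets $W(v_k)$ into the triples of \cite{khs}, and $\sigma$ is constant on each triple. If three branches join $w$ to $a_1,a_2,a_3$, then $j-k$ is constant modulo three on the triple. Otherwise, $j$ is constant. In both cases $\sum_k\tau^{k+j}=0$. Thus $\sum_k\tau^kF^\delta(v_k)=0$, which says that the discrete integral of $F^\delta$ around the dual triangle vanishes.

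\emph{2. Growth.} We surround each $s\in S$ with a disc that avoids $v$, the boundary, and the other discs. We let $\mathcal{E}$ be the event that every $s\in S$ has four arms to the boundary of its disc. If $s$ lacks these arms, then flipping it preserves $j(\xi)$ and reverses $\sigma$. So we may insert the indicator of $\mathcal{E}$ into (\ref{spinor}), and (\ref{fourarm}) gives
\be\label{growth}
|F^\delta(v)|\leq C\,\mathrm{dist}(v,S)^{-4/3}.
\ee

\emph{3. Equicontinuity away from $S$.} We fix $d$ smaller than one third of the distances between the $a_j$. Suppose that $\mathrm{dist}(v,S)\geq3d$ and that a path $\pi\subset B(v,r)$ joins $v$ to $v'$. We take the discs of $\mathcal{E}$ disjoint from $B(v,d)$ and the cuts disjoint from $\pi$. Adding $\pi$ is a bijection $W(v)\to W(v')$ that preserves $\sigma$ and $\mathcal{E}$. It also preserves $j$ unless the strand joining two of the $a_j$ meets $\pi$. In that case, disjoint paths of $\xi$ join all three $a_j$ to $B(v,r)$.

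Between the radii $r$ and $d$, there is an annulus centered on $v$, with ratio of radii at least $c(d/r)^{1/3}$, of one of the following two kinds.
\begin{itemize}
\item It meets the domain in a half-annulus containing no $a_j$. Then at least two walls cross this half-annulus, and a monochromatic arm runs between them.
\item It lies in the domain together with its inner disc. Then three walls cross it. We condition on the strand from $v$ until it first leaves the outer circle, and we erase this piece. What remains inside that circle is the set of walls of a coloring in which the hexagons along the erased piece share one color and all others are uniform. A remaining wall yields an arm of the opposite color.
\end{itemize}
By item \ref{rsw} of fact \ref{facts}, each of these events has probability at most $C(r/d)^c$, and each is independent of $\mathcal{E}$. Hence $|F^\delta(v)-F^\delta(v')|\leq C(d)\,r^c$, up to the boundary.

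\emph{4. Boundary values.} If $v$ lies on the arc opposite $a_j$, then $j(\xi)=j\pm1$, and this value records the crossing event of the quad with marked points $a_1,a_2,a_3,v$. Also, $\sigma=\pm\chi_S$ has mean zero. Therefore
\be\label{bv}
F^\delta(v)=\pm\ii\sqrt3\,\tau^j\,\alpha^{-n}\hat f(S).
\ee

By these properties and Morera's theorem, a subsequence of $F^\delta$ converges to a holomorphic spinor $F$ that is continuous up to the boundary. We transfer it to $\HH$, with $a_1<a_2<a_3$, and we consider
\be
P(x):=F(x)\,R(x)\prod_{j=1}^3(x-a_j)^{-1/3},
\ee
where we regard $R$ as a spinor too. Then $P$ is single-valued. As $x$ passes any $a_j$ from right to left, the line that contains $F(x)$ turns by $-2\pi/3$ according to (\ref{bv}), and the last factor turns by $-\pi/3$. So a constant multiple of $P$ is real on $\mathbb{R}\setminus\{a_1,a_2,a_3\}$, and $P$ extends by reflection. It is $O(|x-a_j|^{-1/3})$ near $a_j$ and, by (\ref{growth}), $O(|x-z_j|^{-5/6})$ near $z_j$. All of its finite singularities are thus removable. Finally, $P(x)=O(|x|^{n-1})$ at infinity, so $P$ is a polynomial of degree at most $n-1$.

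For real $x$, we have $|R(x)|=\prod_j|x-z_j|$. Thus (\ref{bv}) shows that $Q_n$ is a polynomial of degree at most $n-1$ in any one of the $x_i$ if the other three are fixed. Interpolation then shows that it is a polynomial in all four.
\end{proof}

In particular, $Q_1$ does not depend on $\bx$. Because $A_1$ and $Z_1$ are both translation invariant and homogeneous of degree $-5/4$, $Q_1$ is a constant, and it is positive by item \ref{arms} of fact \ref{facts}. We define $b>0$ by
\be\label{onepoint}
A_1=c_0\,b\,Z_1.
\ee
This is the known pivotal density, and it is theorem \ref{fourierthm} for $n=1$.

\section{Null-state equations and interval collapse}\label{pdesect}

In this section, we extract two more properties of $A_n$ from the exploration path. The first is a differential equation, and the second is a recursion in $n$.

\subsection{The null-state PDE}

\begin{table}[t]
\centering
\begin{tabular}{p{2.2cm}p{2.2cm}p{2.2cm}l}
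Variable $p$ & Charge $q_p$ & Weight $h_p$ & CFT interpretation\\
\hline
$x_i$ & $1$ & $0$ & one-leg boundary operator, $\kappa=6$\\
$z_j$, $\bar z_j$ & $-3/2$ & $5/8$ & chiral half of the energy operator\\
$u_j$ & $3$ & $1$ & screening charge
\end{tabular}
\caption{The charges $q_p$ and weights $h_p=q_p(q_p-1)/6$ of the variables in (\ref{Z}, \ref{J}).}
\label{charges}
\end{table}

With the charges of table \ref{charges}, both $Z_n$ and its product with the integrand of (\ref{J}) are locally constant multiples of functions of the form $Y=\prod_{p<p'}(p-p')^{q_pq_{p'}/3}$. If $w$ is a variable of charge $1$ or $-3/2$, then
\be\label{Dw}
\mathcal{D}_wY=0,\qquad\mathcal{D}_w:=\frac{3}{2q_w^2}\,\partial_w^2+\sum_{p\neq w}\left(\frac{\partial_p}{p-w}-\frac{h_p}{(p-w)^2}\right),
\ee
where the sum runs over the other variables of $Y$. Indeed, the terms of $\mathcal{D}_wY/Y$ that involve two variables besides $w$ cancel. The coefficient of $(p-w)^{-2}$ is $q_p^2/6+q_p(q_w/3-1/(2q_w))-h_p$, which vanishes for both values of $q_w$.

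Because $Q_n$ is a polynomial in $x_4$, we may evaluate it at complex $x_4$. Below, $\partial_4:=\partial/\partial x_4$, and the Wirtinger derivative $\partial_{z_j}$ acts on the coefficients of this polynomial in the sense of distributions.

\begin{lem}\label{pdelem}
For each $j\in\{1,\ldots,n\}$, we have
\be\label{residue}
\big[\big(\partial_{z_j}+\tfrac32\partial_4\big)Q_n\big]_{x_4=z_j}=0.
\ee
\end{lem}

\begin{proof}
In the discrete half-plane, we run the exploration path from $x_4$. We stop it at capacity time $t$ or when its driving function $W$ has moved a distance $\epsilon$, whichever comes first, and we call this time $T$. For small $t$ and $\epsilon$, the path stays away from $S$ and from $x_1,x_2,x_3$. Given the path, $f$ is the crossing indicator $f_T$ of the slit quad, with the tip in place of $x_4$. Hence $\hat f(S)=\E\hat f_T(S)$, and $|\hat f_T(S)|\leq C\alpha^n$ by (\ref{freeze}). Item \ref{sle} of fact \ref{facts} and lemma \ref{existlem} now give
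\be
A_n(\bx;\bz)=\E\Big[\prod_j|g_T'(z_j)|^{5/4}\,A_n\big(g_T(x_1),g_T(x_2),g_T(x_3),W_T;g_T(\bz)\big)\Big],
\ee
where $W$ is a Brownian motion of variance $6t$ started at $x_4$, and $\partial_tg_t=2/(g_t-W_t)$.

By lemma \ref{polylem}, all $x_4$-derivatives of $A_n$ are continuous. We integrate against a test function of $(x_1,x_2,x_3,\bz)$, move $g_T$ onto the test function by a change of variables, apply It\^o's formula, and let $t\to0$. This gives $\mathcal{D}_{x_4}A_n=0$ in the sense of distributions. Because $\mathcal{D}_{x_4}Z_n=0$, it follows that
\be
\frac32\,\partial_4^2Q_n+\sum_{p\neq x_4}\frac{(q_p\partial_4-\partial_p)Q_n}{x_4-p}=0.
\ee
After multiplication by $\prod_{p\neq x_4}(x_4-p)$, this is a polynomial identity in $x_4$. Setting $x_4=z_j$ in it leaves only the term with $p=z_j$, which is (\ref{residue}).
\end{proof}

\subsection{Collapsing an interval onto a marked point}

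Next, we collapse $[\bar z_n,z_n]$ onto $x_4$. From afar, a pivotal hexagon near $x_4$ should look like a small displacement of $x_4$. The next lemma makes this precise by reducing it to the explicit formulas (\ref{cardy}, \ref{onepoint}).

\begin{lem}\label{collapselem}
For $n\geq2$ and distinct points $\bz'=(z_1,\ldots,z_{n-1})$, we have
\be\label{collapse}
\lim_{\rho\to0}\rho^{1/4}A_n(\bx;\bz',x_4+\ii\rho)=b\,\partial_4A_{n-1}(\bx;\bz').
\ee
\end{lem}

\begin{proof}
We work in the discrete half-plane. We let $S'$ approximate $\bz'$, let $s$ approximate $x_4+\ii\rho$, and let $f^+$ be the crossing indicator with $x_4$ moved to $x_4+\rho$. We apply (\ref{freeze}) to $S'$ and
\be
G:=\frac{\rho^{1/4}}{2\alpha}\,\nabla_sf-\frac b\rho\,(f^+-f).
\ee
As $\delta\to0$, $\alpha^{1-n}\E[G\chi_{S'}]$ tends to $\rho^{1/4}A_n$ minus $b$ times a difference quotient of $A_{n-1}$. Thus, it suffices to show that
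\be\label{goalG}
\limsup_{\delta\to0}\max_\zeta|\E^\zeta G|\leq C\rho^{1/4}.
\ee

We fix $\epsilon$ so that $B(x_4,\epsilon)$ avoids $K$ and $x_3$, and we set $r:=\rho^{2/3}$. We run the exploration path from $x_2$ until it lands on $\mathbb{R}\setminus(x_1,x_3)$. The landing point determines both $f$ and $f^+$. If the path lands before it reaches $B(x_4,r)$, then $G=0$. Otherwise, we stop it as it reaches this disc. The latter event, which we call $\mathcal{H}$, requires two half-plane arms from $r$ to $\epsilon$, so $\PP^\zeta(\mathcal{H})\leq Cr$.

On $\mathcal{H}$, we give fresh uniform colors to the unexplored hexagons of $K$, and we call the resulting value $G'$. For either color of $s$, the old and new colorings continue the path identically, unless it leaves $B(x_4,\epsilon)$ before it lands. In that case, the path has crossed the half-annulus twice, which gives three alternating half-plane arms. Also, $\nabla_sf$ vanishes unless $s$ has four arms to distance $\rho/2$. By independence and (\ref{fourarm}),
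\be\label{err1}
\E^\zeta\big[|G-G'|;\mathcal{H}\big]\leq Cr^2\big(\rho^{1/4-4/3}+\rho^{-1}\big)\leq C\rho^{1/4}.
\ee

Given the stopped path, the new coloring is critical percolation in the slit quad. We claim that the conditional mean of $G'$ is at most $C\rho/r^2+o(1)$ in modulus, uniformly in the path. By compactness, it suffices to check this along sequences of slit quads that converge, possibly with merging marked points. The limit domain contains the half-disc of radius $r$ about $x_4$. So only the two arcs next to the tip can shrink to a point. If one does, then both terms of the mean vanish in the limit. Indeed, item \ref{exist2} of lemma \ref{existlem} applies to the first, and item \ref{rsw} of fact \ref{facts} applies to the second because $f^+\neq f$ requires arms from $[x_4,x_4+\rho]$ to both of these arcs.

Otherwise, we map the limit domain onto $\HH$ by $g$, with $g(x_4)=x_4$, $g'(x_4)=1$, and the tip sent to infinity. This map extends to $B(x_4,r)$ by reflection. By Koebe's theorems, $g'=1+O(\rho/r)$ on $B(x_4,\rho)$, and the images $\tilde x_1,\tilde x_3$ of $x_1,x_3$ lie at distance at least $r/4$ from $x_4$. Thus
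\be
M:=c_0\,|\tilde x_1-\tilde x_3|^{1/3}\,|x_4-\tilde x_1|^{-2/3}\,|x_4-\tilde x_3|^{-2/3}\leq C/r.
\ee
By (\ref{onepoint}), the mean of the first term of $G'$ tends to $bM(1+O(\rho/r))$. By (\ref{cardy}), so does the mean of $b(f^+-f)/\rho$. This proves the claim.

The claim and the bound on $\PP^\zeta(\mathcal{H})$ give $|\E^\zeta[G';\mathcal{H}]|\leq C\rho^{1/3}+o(1)$. Together with (\ref{err1}), this is (\ref{goalG}).
\end{proof}

\section{The Coulomb gas solution}\label{gassect}

In this section, we prove theorem \ref{fourierthm}. As in \cite{fk123,fk4}, there are two steps. We evaluate the collapse limits of the Coulomb gas integral, and we show that a solution with vanishing collapse limits is zero.

\subsection{Collapse limits of the Coulomb gas integral}

\begin{lem}\label{gaslem}
Suppose that $n\geq2$ and $\re z_1<\ldots<\re z_n$.
\begin{enumerate}
\item\label{gas1} $J_n$ does not depend on $m$, is a polynomial of degree at most $n-1$ in each $x_i$, and satisfies (\ref{residue}).
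\item\label{gas2} If $z_j=x_4+\ii\rho$, then $\rho^{1/4}Z_nJ_n\to\partial_4(Z_{n-1}J_{n-1})$ as $\rho\to0$, where $z_j$ is omitted on the right side.
\end{enumerate}
\end{lem}

\begin{proof}
The integrand of (\ref{J}) is $O(u_k^{-2})$ as $u_k\to\infty$, so its $u_k$-integral over $\Gamma_1+\dotsm+\Gamma_n$ vanishes. It is also antisymmetric, so the integral vanishes whenever two variables share a contour. Hence, we may replace $\Gamma_{m+1}$ with $-\Gamma_m$, which proves independence of $m$. The degree bound is evident. For (\ref{residue}), we note that
\be
\big(\partial_{z_j}+\tfrac32\partial_4\big)\frac{u-x_4}{(u-z_j)^{3/2}}=\frac32\,\frac{z_j-x_4}{(u-z_j)^{5/2}}
\ee
vanishes at $x_4=z_j$, and we apply this to each integration variable.

For item \ref{gas2}, we choose $m\neq j$ and keep the contours fixed as $\rho\to0$. Then $R(u)\to(u-x_4)\tilde R(u)$, where $\tilde R$ omits the $j$th factor and has the sign $(-1)^{n-j}$ at $x_4$. Near $u=x_4$, we define
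\be
h(u):=(-1)^{n-j}\,\tilde R(u)^{-1}\prod_{i\leq3}(u-x_i)^{1/3}\prod_{k\neq j,m}(u_k-u).
\ee
Thus $h(x_4)$ is exactly the $x_4$-dependent factor in the product of $Z_{n-1}$ with the integrand of $J_{n-1}$.

In the limit, the factors of (\ref{J}) that contain $u_j$ multiply to $\pm(u_j-x_4)^{-2}h(u_j)^3$. The sign is negative precisely if $m>j$. That is also precisely when deleting $z_j$ lowers the index $m$ by one, so the prefactor $(-1)^{m-1}$ absorbs it. Next,
\be
\oint_{\Gamma_j}\frac{\dd u}{6\pi\ii}\,\frac{h(u)^3}{(u-x_4)^2}=h(x_4)^2\,h'(x_4).
\ee
The remaining $x_4$-dependent factors are $\prod_{k\neq j,m}(u_k-x_4)^{-2}$ in the integrand and $\tilde R(x_4)^2\prod_{i\leq3}(x_4-x_i)^{-2/3}$ in the limit of $\rho^{1/4}Z_n$. Their product is $h(x_4)^{-2}$. We are left with the formula for $Z_{n-1}J_{n-1}$, with $h'(x_4)$ in place of $h(x_4)$.
\end{proof}

\subsection{Uniqueness}

Each equation (\ref{residue}) constrains the polynomial at just one value of $x_4$. However, there are $n$ such values, and the degree is less than $n$. This is enough to close the system.

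\begin{lem}\label{uniquelem}
Let $I_1,\ldots,I_n$ be disjoint bounded open intervals, and let $V:=\{\bz\in\HH^n\,|\,\re z_j\in I_j\text{ for all }j\}$. Let $D(x_4;\bz)$ be a polynomial in $x_4$ of degree less than $n$, whose coefficients are continuous on $V$ and bounded on bounded subsets of $V$. Suppose that for each $j$, $D$ satisfies (\ref{residue}), and $D(\re z_j;\bz)\to0$ as $\im z_j\to0$ with all other coordinates fixed. Then $D=0$.
\end{lem}

\begin{proof}
We set $D_j(\bz):=D(z_j;\bz)$. By Lagrange interpolation, $D(x;\bz)=\sum_k\ell_k(x)D_k(\bz)$, where $\ell_k(x)=\prod_{l\neq k}(x-z_l)/(z_k-z_l)$. The chain rule and (\ref{residue}) then give
\be\label{system}
\partial_{z_j}D_j=-\frac12\,(\partial_4D)(z_j;\bz)=-\frac12\sum_{k=1}^n\ell_k'(z_j)\,D_k,\qquad j\in\{1,\ldots,n\}.
\ee
This is a square first-order system. Its coefficients are analytic on the larger set $\tilde V:=\{\bz\in\mathbb{C}^n\,|\,\re z_j\in I_j\text{ for all }j\}$.

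We extend every $D_j$ by zero to $\tilde V$, and we claim that (\ref{system}) still holds in the sense of distributions. The $j$th equation differentiates only in $z_j$, so a jump across $\im z_k=0$ with $k\neq j$ does not affect it. Also, $D_j=D(\re z_j;\bz)+O(\im z_j)$ tends to zero boundedly as $\im z_j\to0$. So integration by parts gives no boundary term on $\im z_j=0$, and the claim follows.

Holmgren's theorem \cite{holm} states that if a distribution solves a square first-order linear system with analytic coefficients and vanishes on one side of a non-characteristic hypersurface, then it vanishes near that hypersurface. Now suppose that the support of $(D_1,\ldots,D_n)$ is not empty. We let
\be
\Phi(\bz):=\sum_{j=1}^n\big(\im z_j+\theta_j(\re z_j)\big),
\ee
where $\theta_j\geq0$ is analytic on $I_j$ and tends to infinity at its endpoints. Because every $\im z_j\geq0$ on the support, $\Phi$ attains a minimum there. The determinant of the principal symbol of (\ref{system}) in the direction $\dd\Phi$ is $\prod_j\partial_{z_j}\Phi$, and each factor has imaginary part $-1/2$. So the level set through a minimizing point is non-characteristic, and Holmgren's theorem removes this point from the support, a contradiction. Hence every $D_j$ vanishes, and so does $D$.
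\end{proof}

\begin{proof}[Proof of theorem \ref{fourierthm}]
In view of lemma \ref{existlem}, only (\ref{main}) remains. It holds for $n=1$ by (\ref{onepoint}), and we assume that it holds for $n-1$. We choose bounded open intervals $I_1<\ldots<I_n$ with disjoint closures, fix $x_1<x_2<x_3$ to the left of all of them, and set
\be
D:=Q_n-c_0b^nJ_n.
\ee
By lemmas \ref{polylem}, \ref{pdelem}, and \ref{gaslem}, $D$ has degree less than $n$ in $x_4$ and satisfies (\ref{residue}).

Next, we check boundedness on bounded subsets of $V$. For $J_n$, it is clear because we may keep the contours fixed. For $Q_n$, we momentarily let $\bx$ range over a small box in which every $x_i$ stays away from the intervals. If $\nabla_Sf\neq0$, then each $s_j$ is pivotal for some coloring of $S$. With $y_j:=\im z_j$ small, this forces four arms from $s_j$ to distance $y_j/2$, and three half-plane arms about $\re z_j$ from $2y_j$ to a fixed distance. These events lie in disjoint regions. So item \ref{arms} of fact \ref{facts} gives
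\be
|A_n|\leq C\prod_jy_j^{-5/4}\,y_j^2\leq CZ_n.
\ee
Thus the polynomial $Q_n$ is bounded on the box, and its coefficients are bounded too.

Finally, we set $x_4=\re z_j$ and let $y_j\to0$. By lemma \ref{collapselem}, item \ref{gas2} of lemma \ref{gaslem}, and the induction hypothesis, $y_j^{1/4}Z_nD\to0$. Because $y_j^{1/4}Z_n$ has a positive limit, $D\to0$. Lemma \ref{uniquelem} now gives $D=0$. Since $D$ is a polynomial in $x_1,x_2,x_3$, our restriction on these points is immaterial.
\end{proof}

\begin{cor}\label{bpzcor}
Wherever the real parts of the $z_j$ are distinct, $A_n$ satisfies $\mathcal{D}_wA_n=0$ (\ref{Dw}) for each of its $2n+4$ variables $w$. In particular,
\be\label{bulkbpz}
\Bigg[\frac23\,\partial_{z_j}^2+\sum_{i=1}^4\frac{\partial_{x_i}}{x_i-z_j}+\sum_{\substack{p\in\{z_k,\bar z_k\}_{k=1}^n\\ p\neq z_j}}\left(\frac{\partial_p}{p-z_j}-\frac{5/8}{(p-z_j)^2}\right)\Bigg]A_n=0.
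\ee
\end{cor}

\begin{proof}
We apply (\ref{Dw}) to the product $Y$ of $Z_n$ with the integrand of (\ref{J}). Because $h_{u_k}=1$, the term with $p=u_k$ equals $\partial_{u_k}[Y/(u_k-w)]$, and it integrates to zero around the closed contour $\Gamma_k$.
\end{proof}

In CFT, the energy operator of percolation is identified with the Kac operator $\phi_{2,1}$ of weights $(5/8,5/8)$ \cite{df}, and (\ref{bulkbpz}) expresses the decoupling of its level-two null state. Corollary \ref{bpzcor} confirms this prediction for the crossing correlation functions. We note that no exploration path starts at $z_j$. The equation in $z_j$ arises only through the identification (\ref{main}).

\section{Near-critical crossing probabilities}\label{seriessect}

In this section, we prove theorem \ref{seriesthm}. To pass to the limit in (\ref{walsh}), we must control large sets $S$ and sets with nearby points. One estimate does both. Its proof uses disjoint annuli, in the manner of the annulus structures of \cite{gps10}.

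\begin{lem}\label{sumlem}
Let $\Lambda$ be a compact subset of $\Omega$, or the whole closed rectangle in the second case of theorem \ref{seriesthm}. Then for $\beta\in[1,5/4]$, all $n\geq1$, and all small $\delta$,
\be\label{sumbound}
\sum_{S\subset\Lambda,\,|S|=n}\delta^{2n}\,\big|\alpha^{-n}\hat f(S)\big|^\beta\leq\frac{C^n\,n^{2\beta n/3}}{n!}.
\ee
\end{lem}

\begin{proof}
We order $S$ so that each $s_k$ is as far as possible from $\{s_1,\ldots,s_{k-1}\}$, and we call this distance $d_k$, with $d_1:=\mathrm{diam}\,\Lambda$. Then $d_1\geq d_2\geq\ldots\geq d_n$, and every point of $S$ lies within $d_{k+1}$ of $\{s_1,\ldots,s_k\}$. We consider the annuli $\{r/2<|z-s_k|<r\}$ with $r$ dyadic and $C\delta\leq r\leq d_k/4$. We call such an annulus \emph{good} if no point of $S$ has its distance from $s_k$ in $[r/8,8r]$.

Good annuli are disjoint. Indeed, suppose that two of them meet, with centers $s_k\neq s_l$ and radii $r\leq r'$. Then $|s_k-s_l|<2r'$, so goodness gives $|s_k-s_l|<r'/8$, and therefore $r>3r'/8$. This contradicts $|s_k-s_l|\geq\min(d_k,d_l)\geq4r$.

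At most $Cn$ annuli are not good. Indeed, every point of $S$ lies within $r/16$ of the set $\{s_l\,|\,d_l>r/16\}$. So if the annulus of radius $r$ about $s_k$ is not good, then this set contains a point $s_l\neq s_k$ within $9r$ of $s_k$. We charge the annulus to the later of $s_k$ and $s_l$, whose $d$-value lies in $(r/16,9r]$. A given point is charged at boundedly many radii. At each radius, it is charged by boundedly many centers, because those centers are $4r$ apart and within $9r$ of it.

We also discard the annuli larger than a small fixed radius, of which there are at most $Cn$. The remaining good annuli form at most $Cn$ runs of consecutive radii. If $\nabla_Sf\neq0$, then each $s_k$ is pivotal for some coloring of $S$, so four arms cross every run. In the rectangle, a run may meet the boundary. At the scales that meet one side (resp.\ two sides), we then have three half-plane (resp.\ two quarter-plane) alternating arms. Both events have exponent two \cite{nolin,gps10}, so the probability of the run is still at most $C$ times the four-arm probability. Independence and item \ref{arms} of fact \ref{facts} now give
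\be
|\hat f(S)|\leq\PP(\nabla_Sf\neq0)\leq C^n\prod_k\alpha_4(\delta,d_k)\leq C^n\alpha^n\prod_kd_k^{-4/3}.
\ee

Finally, we say that $s_k$ has \emph{level} $l\geq0$ if $2^{-l-1}<d_k/d_1\leq2^{-l}$. For $l\geq1$, each point of level $l$ lies within $2^{-l}d_1$ of the points of smaller level. So once those are chosen, at most $N_l:=C\delta^{-2}\min(1,n4^{-l})$ hexagons are available, and there are at most $N_l^{n_l}/n_l!$ ways to choose $n_l$ points of level $l$. We sum over all $n_0+n_1+\dotsm=n$ with the multinomial theorem. This bounds the left side of (\ref{sumbound}) by
\be
\frac{C^n}{n!}\Bigg(\sum_{l\geq0}\min(1,n4^{-l})\,2^{4\beta l/3}\Bigg)^n.
\ee
Because $4\beta/3\leq5/3<2$, the inner sum is at most $Cn^{2\beta/3}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{seriesthm}]
We regard $\alpha^{-n}\hat f(S)\prod_{s\in S}\lambda(s)$ as a symmetric step function of $\bz$, equal to zero if two points share a hexagon. The terms of (\ref{walsh}) with $|S|=n$ add up to $1/n!$ times its integral. By theorem \ref{fourierthm}, it converges almost everywhere to $A_n^\Omega\prod_j\lambda(z_j)$. By lemma \ref{sumlem} with $\beta=5/4$, it is uniformly integrable, so it converges in $L^1$. By the same lemma with $\beta=1$, its contribution to (\ref{walsh}) is at most $(C\sup|\lambda|)^nn^{-n/3}$, uniformly in $\delta$. Dominated convergence of the sum over $n$ completes the proof.
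\end{proof}

In physical terms, (\ref{series}) is the conformal perturbation series of the crossing probability in the thermal direction. Theorem \ref{seriesthm} shows that this series needs no counterterms, converges for every value of the coupling, and sums to the true scaling limit. It also has a probabilistic reading. If we couple all values of $p$ monotonically, then a rectangle first acquires an open crossing at a random threshold $p_*$. With $\lambda$ constant, (\ref{series}) is the limiting distribution function of $(2p_*-1)\alpha/\delta^2$.

\section{Summary}

In this article, we find the scaling limit of the crossing probability of near-critical site percolation on the triangular lattice. In section \ref{spinorsect}, a holomorphic spinor shows that the limiting Fourier--Walsh coefficient $A_n$ is an explicit prefactor times a polynomial in the marked points. In section \ref{pdesect}, the exploration path gives a first-order equation for this polynomial and shows that collapsing an interval $[\bar z_j,z_j]$ sends $A_n$ to a derivative of $A_{n-1}$. In section \ref{gassect}, we prove that these properties determine $A_n$. This identifies it with the Coulomb gas integral (\ref{main}) and yields the null-state PDEs (\ref{bulkbpz}) of the energy operator. In section \ref{seriessect}, we sum these coefficients to obtain the everywhere-convergent series (\ref{series}), whose leading term is Cardy's formula.

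\appendix

\section{Proof of lemma \ref{existlem}}\label{app}

In this appendix, we prove that the limit (\ref{cov}) exists. Item \ref{exist2} of the lemma is immediate. A pivotal hexagon has four arms in a fixed disc and, independently, an arm from that disc to the vanishing arc. By item \ref{rsw} of fact \ref{facts}, this has probability $o(\alpha)$. We prove item \ref{exist1} in three steps.

\subsection{Stability under changes of the boundary}\label{stab}

We let $\phi$ map a rectangle $(0,L)\times(0,1)$ conformally onto $\Omega$, with $f$ corresponding to a horizontal crossing. We let $f_t$ be the crossing indicator of $\phi([t,L-t]\times[t,1-t])$. We claim that for any compact $K\subset\Omega$,
\be\label{stability}
\lim_{t\to0}\limsup_{\delta\to0}\max_\zeta\PP^\zeta(f\neq f_t)=0.
\ee
The argument is the standard lowest-crossing one, as in \cite{ss}. In the rectangular coordinates of $\Omega^\delta$, of length $L_\delta\to L$, both $f$ and $f_t$ lie between the crossing indicators of $[0,L_\delta]\times[2t,1-2t]$ and $[2t,L_\delta-2t]\times[0,1]$. We pass from one of these rectangles to the other by moving one side at a time. By duality and symmetry, it suffices to consider moving the left side from $2t$ to $0$.

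Suppose that the shorter rectangle is crossed and the longer one is not. We condition on the lowest open crossing of the shorter one, with left endpoint $p$. Then a closed path runs through unexplored hexagons from the top side to within $2t$ of $p$. If $p$ is farther than $\sqrt t$ from the top side, then this path crosses a half-annulus with radii of orders $t$ and $\sqrt t$. Otherwise, the open crossing itself crosses a quarter-annulus with radii of orders $\sqrt t$ and $t^{1/4}$. For small $t$, both regions avoid $K$, so item \ref{rsw} of fact \ref{facts} gives (\ref{stability}). With Smirnov's theorem applied to $f_t$, this also settles the case $n=0$.

\subsection{Equicontinuity}\label{equi}

By (\ref{freeze}), $\alpha^{-n}\hat f(S)$ is locally bounded. We show that it changes by $o(1)$ if we replace one hexagon $s\in S$ with another hexagon $s'$ that has the same limit $z$.

First, we suppose that $n=1$. We let $f'$ be the crossing indicator of the translate $\Omega^\delta+s-s'$, so $\hat f(\{s'\})=\hat f'(\{s\})$. This translate converges to $\Omega$ too. Thus (\ref{stability}) and (\ref{freeze}) with $G=f-f'$ prove the assertion.

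For general $n$, we let $K$ surround the other points of $S$, and we choose $B(z,\epsilon)\subset\Omega\setminus K$. By (\ref{freeze}), it suffices to show that $\E^\zeta[\nabla_sf-\nabla_{s'}f]=o(\alpha)$ uniformly in $\zeta$. We run the exploration paths from all four marked points until they reach $B(z,r)$. If one of them fails to do so, then neither hexagon is pivotal. Otherwise, $f$ is the crossing indicator of the unexplored quad $\Omega'$ containing $z$, whose marked points are the four tips.

We give fresh colors to the unexplored hexagons of $K$. This can change $\nabla_sf$ only if $s$ has four arms to distance $r/2$ and an interface returns from $B(z,r)$ to distance $\epsilon$. In that case, more than four interfaces, and hence six alternating arms, cross the annulus. The same holds for $s'$. Therefore,
\be
\big|\E^\zeta[\nabla_sf-\nabla_{s'}f]\big|\leq\sup_{\Omega'}\big|\E_{\Omega'}[\nabla_sf-\nabla_{s'}f]\big|+C\alpha\,r^{-4/3}r^2,
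\ee
where $\E_{\Omega'}$ refers to critical percolation in $\Omega'$. For fixed $r$, any sequence of quads $\Omega'$ has a convergent subsequence, possibly with merging marked points. So the supremum is $o(\alpha)$ by the case $n=1$ and item \ref{exist2} of the lemma. Letting $r\to0$ proves the assertion.

\subsection{Convergence and covariance}

We choose disjoint discs $U_j$ centered on the $z_j$ and compactly contained in $\Omega$. We let $B_j:=B(z_j,2\rho)$, and we let $\psi_j\geq0$ be a continuous function of integral one supported in $B(z_j,\rho)$. We define $\nabla_Bf$ in the same way as $\nabla_Sf$, but with the entire discs $B_j$ forced open or closed.

If some $s_j$ lacks four arms to $\partial U_j$, then $\nabla_Sf=0$. Suppose that every $s_j$ has these arms and that no annulus $U_j\setminus B_j$ has six. Then each annulus has exactly two open and two closed crossing clusters. Forcing $s_j$ to a color joins the two clusters of that color, just as forcing $B_j$ does, so $\nabla_Sf=\nabla_Bf$. The remaining colorings have probability at most $C\alpha^n\rho^{-4/3}\rho^2$. Hence
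\be\label{meso}
\sum_{s_1,\ldots,s_n}\alpha^{-n}\hat f(S)\prod_j\delta^2\psi_j(s_j)=2^{-n}\,\E\Big[\nabla_Bf\prod_j\mu_\delta^{U_j}(\psi_j)\Big]+O(\rho^{2/3}).
\ee

For fixed $\rho$, the product on the right side is bounded in $L^2$ because its factors are independent. By (\ref{stability}) and the Cauchy--Schwarz inequality, we may replace $f$ with $f_t$, with an error that vanishes as $t\to0$. Now $\nabla_Bf_t$ is a function of the open connections among the circles $\partial B_j$ and two sides of a piecewise smooth quad. So by items \ref{sle} and \ref{pivmeas} of fact \ref{facts}, the expectation in (\ref{meso}) converges as $\delta\to0$, and its limit does not depend on the approximation $\Omega^\delta$. By section \ref{equi}, the left side of (\ref{meso}) differs from the value of $\alpha^{-n}\hat f$ at $\bz$ by an amount that vanishes as $\delta\to0$ and then $\rho\to0$. This proves convergence.

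Finally, we repeat the argument in $\varphi(\Omega)$ with $\varphi(U_j)$, $\varphi(B_j)$, and the test functions $(\psi_j|\varphi'|^{-3/4})\circ\varphi^{-1}$. By the same two items, the expectation in (\ref{meso}) has the same limit as before. The new test functions have integrals tending to $|\varphi'(z_j)|^{5/4}$ as $\rho\to0$, and this gives (\ref{cov}). Because the convergence holds along every approximating sequence of marked points and hexagons, $A_n$ is continuous. \hfill$\square$

\end{document}
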